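\documentclass[a4paper,fleqn,11pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\qto}{\xrightarrow{q}}
\newcommand{\graphs}{\mathcal{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\rank}{rank}

\title{Projective rank and the quantum chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The projective rank $\xi_f$, introduced by Man\v{c}inska and Roberson, is a quantum counterpart of the fractional chromatic number and a lower bound on the quantum chromatic number $\chi_q$. We prove two bounds in the opposite direction: every graph on $n$ vertices satisfies $\chi_q\le4\xi_f\ln(2n)+5$ and $\chi_q\le3500\,\xi_f^2$. The second has no classical analogue. It implies that the Kneser graphs $K(3r,r)$ have bounded quantum chromatic number, so the chromatic number is not bounded by any function of the quantum chromatic number.

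The first bound is a case of a covering theorem for quantum homomorphisms, which makes Vrana's probabilistic refinement available in the quantum asymptotic spectrum of graphs. We deduce that this spectrum is convex, that the regularized quantum chromatic number equals the projective rank, and that maximally entangled states with projective measurements achieve the entanglement-assisted Witsenhausen rate.
\end{abstract}

\section{Introduction}

The quantum chromatic number $\chi_q(G)$ of a graph $G$ \cite{cameron} is the least $k$ for which there are projections $P_v^c$ ($v\in V(G)$, $c\in[k]$) on a nonzero finite dimensional Hilbert space with
\begin{equation}
\sum_{c\in[k]}P_v^c=1\quad\text{for every }v,\qquad P_u^cP_v^c=0\quad\text{for every }\{u,v\}\in E(G)\text{ and }c\in[k].
\end{equation}
It is the number of colours with which two entangled players can win the colouring game on $G$ with certainty. One dimensional solutions are ordinary colourings, so $\chi_q\le\chi$.

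A basic question is how large $\chi$ can be in terms of $\chi_q$. For Hadamard graphs it is exponentially large \cite{frankl,bcw,avis}. Ciardo \cite{ciardo} showed that the gap is unbounded, even with $\chi_q=3$, if a pseudo-telepathy version of the $d$-to-$1$ games conjecture holds. We know of no earlier unconditional proof that it is unbounded.

Man\v{c}inska and Roberson \cite{mr} defined the projective rank $\xi_f(G)$ as the infimum of $d/r$ over all assignments of $r$ dimensional subspaces of $\mathbb{C}^d$ to the vertices in which adjacent vertices get orthogonal subspaces. They proved $\xi_f\le\chi_q$. Restricting to coordinate subspaces gives the fractional chromatic number $\chi_f$, for which there is a converse \cite{mceliece,lovasz75}:
\begin{equation}\label{eq:classical}
\chi(G)\le(1+\ln|V(G)|)\,\chi_f(G),\qquad\lim_{n\to\infty}\sqrt[n]{\chi(G^{*n})}=\chi_f(G).
\end{equation}
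Here $*$ is the costrong product (Section~\ref{sec:prelim} contains the definitions). Kneser graphs show that the dependence on $|V(G)|$ is necessary \cite{lovasz78}. The general constructions of quantum colourings known to us start instead from orthogonal representations by vectors, that is, from $r=1$ \cite{cameron}.

Behind \eqref{eq:classical} is the principle that a partial homomorphism which succeeds with probability $p$ at each vertex becomes a total one after about $p^{-1}\ln|V(G)|$ attempts. Vrana \cite[Lemma 3.1]{vrana} applied this principle to type classes in strong powers, where the logarithm is negligible. He concluded that each point of Zuiddam's asymptotic spectrum of graphs $\Delta(\graphs)$ \cite{zuiddam} has a probabilistic refinement, and that these refinements form a convex set. Li and Zuiddam \cite{lz} introduced the quantum asymptotic spectrum $\Delta_q(\graphs)\subseteq\Delta(\graphs)$, consisting of the points that are monotone under quantum homomorphisms. It contains the Lov\'asz number, the complex fractional Haemers bound and the projective rank of the complement \cite{lz}. Further points were found in \cite{ggl,md}, a continuum of them in the latter.

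The classical proof of the covering principle breaks down for quantum homomorphisms. Repeated attempts leave a small subspace on which all of them fail. This subspace cannot be discarded, because it is not invariant under the measurements of the other vertices. In this paper we show how to absorb it exactly.

\subsection{Results}

\begin{theorem}\label{thm:main}
Every graph $G$ with $n\ge1$ vertices satisfies
\begin{align}
\chi_q(G)&\le4\,\xi_f(G)\ln(2n)+5,\label{eq:log}\\
\chi_q(G)&\le3500\,\xi_f(G)^2.\label{eq:square}
\end{align}
\end{theorem}

Since $\xi_f\le\chi_f$, every family of graphs with bounded fractional chromatic number has bounded quantum chromatic number. In particular, let $K(3r,r)$ be the graph on the $r$-subsets of $[3r]$ in which disjoint sets are adjacent.

\begin{corollary}\label{cor:kneser}
For every $r\ge1$ we have $\chi_q(K(3r,r))<14000$, while $\chi(K(3r,r))=r+2$.
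\end{corollary}

We do not reach the value $3$ of the conditional result in \cite{ciardo}, and we do not know whether the exponent in \eqref{eq:square} can be lowered.

Inequality \eqref{eq:log} is the case $H=K_1$ of the following covering theorem. The density of a partial quantum homomorphism is its smallest success probability on the maximally mixed state (Definition~\ref{def:partial}).

\begin{theorem}\label{thm:covering}
Let $G$ be a graph with $n\ge1$ vertices. If there is a partial quantum homomorphism from $G$ to $H$ of density at least $p>0$, then $G\qto K_k*H$ for $k=4\lceil p^{-1}\ln(2n)\rceil+1$.
\end{theorem}

With this theorem we can run the method of types on quantum homomorphisms. If $E$ is a quantum homomorphism and $P$ is a distribution on the vertices of its domain, put $E_*P(v)=\sum_xP(x)\tau(E_{x,v})$, where $\tau$ is the normalized trace.

\begin{theorem}\label{thm:convex}
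Let $f\in\Delta(\graphs)$ have logarithmic probabilistic refinement $F$. Then $f\in\Delta_q(\graphs)$ if and only if
\begin{equation}\label{eq:refined}
F(H,P)\le F(G,E_*P)
\end{equation}
for every quantum homomorphism $E$ from $\ol H$ to $\ol G$ and every distribution $P$ on $V(H)$. In particular, the logarithmic refinements of the points of $\Delta_q(\graphs)$ form a convex set.
\end{theorem}

Finally, we express three asymptotic rates in terms of fractional parameters. Below, $\chi_*$ is the entanglement-assisted chromatic number, $\Theta_q$ is the quantum Shannon capacity and $\alpha_p$ is the projective packing number.

\begin{theorem}\label{thm:rates}
Let $G$ be a nonempty graph.
\begin{enumerate}[(i)]
\item $\lim_n\chi_q(G^{*n})^{1/n}=\lim_n\chi_*(G^{*n})^{1/n}=\xi_f(G)$. Moreover, $G\mapsto\xi_f(\ol G)$ is the largest element of $\Delta_q(\graphs)$.
\item $\lim_n\frac1n\log\chi_q(G^{\boxtimes n})=\lim_n\frac1n\log\chi_*(G^{\boxtimes n})=\lim_n\frac1n\log\xi_f(G^{\boxtimes n})$.
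\item $\Theta_q(G)=\lim_n\alpha_p(G^{\boxtimes n})^{1/n}$.
\end{enumerate}
\end{theorem}

The middle term of (ii) is the entanglement-assisted Witsenhausen rate of \cite{briet}. Thus maximally entangled states and projective measurements suffice for asymptotically optimal zero-error source coding.

\subsection{Organization of this paper}

Section~\ref{sec:prelim} fixes notation and states the results that we quote. Section~\ref{sec:covering} proves the absorption lemma, Theorem~\ref{thm:covering} and \eqref{eq:log}. Section~\ref{sec:square} proves \eqref{eq:square} and Corollary~\ref{cor:kneser}. Section~\ref{sec:refinement} treats the quantum asymptotic spectrum. Two random matrix estimates are proved in Appendix~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple, Hilbert spaces are finite dimensional, projections are orthogonal, and $\log$ has base $2$. In the costrong product $G*H$, two pairs are adjacent if they are adjacent in at least one coordinate. The strong product is $G\boxtimes H=\ol{\ol G*\ol H}$. The subgraph induced by $S$ is written $G[S]$.

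\begin{definition}\label{def:partial}
A \emph{partial quantum homomorphism} from $G$ to $H$ is a family $E=(E_{x,y})_{x\in V(G),y\in V(H)}$ of projections on a nonzero Hilbert space such that
\begin{enumerate}[({Q}1)]
\item $E_{x,y}E_{x,y'}=0$ if $y\neq y'$,
\item $E_{x,y}E_{x',y'}=0$ if $\{x,x'\}\in E(G)$ and $\{y,y'\}\notin E(H)$, which includes $y=y'$.
\end{enumerate}
We write $E_x=\sum_yE_{x,y}$ and call $\min_x\tau(E_x)$ the \emph{density} of $E$. If $E_x=1$ for all $x$, then $E$ is a quantum homomorphism in the sense of \cite{mr}, and we write $G\qto H$.
\end{definition}

The following facts are immediate from the definition.
\begin{itemize}
\item If $E$ is a partial quantum homomorphism, then so is $(E_{x,y}\otimes W_x)_{x,y}$ for any projections $W_x$. So is the restriction of $E$ to induced subgraphs of $G$ and $H$.
\item The tensor power $E^{\otimes n}$ is a partial quantum homomorphism from $G^{*n}$ to $H^{*n}$. Its density is the $n$th power of that of $E$.
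\item A partial quantum homomorphism $R$ from $G$ to $K_m*H$ amounts to $m$ partial quantum homomorphisms $R^1,\dots,R^m$ from $G$ to $H$ on a common space, such that $R^1_x,\dots,R^m_x$ are pairwise orthogonal for each $x$. In this case $R_x=\sum_aR^a_x$.
\end{itemize}
In these terms, $\chi_q(G)$ is the least $k$ with $G\qto K_k$, and $1/\xi_f(G)$ is the supremum of the densities of partial quantum homomorphisms from $G$ to $K_1$.

The entanglement-assisted chromatic number $\chi_*(G)$ \cite{briet} is the least $k$ for which there are positive semidefinite matrices $\rho\neq0$ and $\rho_v^c$, $c\in[k]$, with $\sum_c\rho_v^c=\rho$ and $\rho_u^c\rho_v^c=0$ for adjacent $u,v$. We have
\begin{equation}\label{eq:sandwich}
\xi_f(G)\le\chi_*(G)\le\chi_q(G).
\end{equation}
The second inequality is clear. For the first, let $d=\rank\rho$. The subspaces $\bigoplus_c\ran\rho_v^c$ of $(\ran\rho)^{\oplus k}$ have dimension at least $d$ and are orthogonal for adjacent vertices.

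The projective packing number $\alpha_p(G)$ \cite{roberson} is the supremum of $\sum_v\tau(P_v)$ over families of projections with $P_uP_v=0$ for adjacent $u,v$. The quantum independence number $\alpha_q(G)$ is the largest $k$ with $K_k\qto\ol G$, and $\Theta_q(G)=\lim_n\alpha_q(G^{\boxtimes n})^{1/n}$. Given $K_k\qto\ol G$ through $E$, the projections $P_v=\sum_{i\in[k]}E_{i,v}$ show that $\alpha_q\le\alpha_p$.

The asymptotic spectrum $\Delta(\graphs)$ consists of the nonnegative graph parameters $f$ with $f(K_1)=1$ that turn disjoint unions into sums and strong products into products, and satisfy $f(H)\le f(G)$ whenever $\ol H$ has a homomorphism to $\ol G$. The subset $\Delta_q(\graphs)$ is defined by requiring $f(H)\le f(G)$ whenever $\ol H\qto\ol G$.

\begin{theorem}[Li and Zuiddam \cite{lz}]\label{thm:lz}
For every nonempty graph, $\Theta_q(G)=\min_{f\in\Delta_q(\graphs)}f(G)$. The parameter $G\mapsto\xi_f(\ol G)$ belongs to $\Delta_q(\graphs)$. In particular, $\xi_f(G^{*n})=\xi_f(G)^n$.
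\end{theorem}

For a distribution $P$ on $V(G)$, let $T^n_P$ be the set of sequences in $V(G)^n$ with empirical distribution $P$. Let $T^n_{P,\epsilon}$ be the set of those whose empirical distribution is at total variation distance less than $\epsilon$ from $P$. The Shannon entropy is denoted by $\mathrm{H}(P)$.

\begin{theorem}[{Vrana \cite[Theorems 1.1 and 1.2, Propositions 3.3 and 4.2]{vrana}}]\label{thm:vrana}
For $f\in\Delta(\graphs)$ the logarithmic probabilistic refinement
\begin{equation}
F(G,P)=\lim_{\epsilon\to0}\limsup_{n\to\infty}\frac1n\log f(G^{\boxtimes n}[T^n_{P,\epsilon}])
\end{equation}
exists, is continuous in $P$ and has the following properties.
\begin{enumerate}[(i)]
\item If $P$ is rational, then $F(G,P)=\lim_n\frac1n\log f(G^{\boxtimes n}[T^n_P])$, where $n$ runs over the multiples of a common denominator of $P$.
\item $\log f(G)=\max_PF(G,P)$.
\item $\mathrm{H}(P)\le F(G,P)+F(\ol G,P)$.
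\item A convex combination of logarithmic refinements of points of $\Delta(\graphs)$ is again the logarithmic refinement of such a point.
\end{enumerate}
\end{theorem}

\section{Covering with partial quantum homomorphisms}\label{sec:covering}

We begin with independent attempts, of which the first successful one is used. The same device appears in remote state preparation \cite{bennett}.

\begin{lemma}\label{lem:repeat}
Let $E$ be a partial quantum homomorphism from $G$ to $H$ and $m\ge1$. Then there is a partial quantum homomorphism $R$ from $G$ to $K_m*H$ with $1-R_x=(1-E_x)^{\otimes m}$ for all $x$.
\end{lemma}
\begin{proof}
For $a\in[m]$ put $R^a_{x,y}=(1-E_x)^{\otimes(a-1)}\otimes E_{x,y}\otimes1^{\otimes(m-a)}$. Each $R^a$ satisfies (Q1) and (Q2) because of its $a$th factor. If $a<b$, then $R^a_xR^b_x=0$, again because of the $a$th factor. The sum $\sum_aR^a_x$ telescopes to $1-(1-E_x)^{\otimes m}$.
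\end{proof}

The next lemma is the absorption step. It says that it is enough to succeed on a fixed half of the space.

\begin{lemma}\label{lem:half}
Let $G$ be nonempty and let $R$ be a partial quantum homomorphism from $G$ to $K_m*H$ on a space $\mathcal{B}$. Suppose that a subspace $\mathcal{T}$ with $\dim\mathcal{T}\ge\frac12\dim\mathcal{B}$ is contained in $\ran R_x$ for every $x$. Then $G\qto K_{4m+1}*H$.
\end{lemma}
\begin{proof}
Put $N_x=1-R_x$ and choose a unitary $S$ on $\mathcal{B}$ that maps $\mathcal{T}^\perp$ into $\mathcal{T}$. The range of $N_x$ lies in $\mathcal{T}^\perp$ and that of $SN_xS^*$ lies in $\mathcal{T}$, so
\begin{equation}\label{eq:disjointfailure}
N_x\cdot SN_{x'}S^*=0\qquad\text{for all }x,x'\in V(G).
\end{equation}

The graph $H$ is nonempty, since $R_x\ne0$. Hence $G$ has an ordinary homomorphism to $K_{|V(G)|}*H$. Let $k$ be minimal with $G\qto K_k*H$, and put $s=\lceil k/2\rceil$. Adding a zero family if $k$ is odd, we obtain partial quantum homomorphisms $X^1,\dots,X^s,Y^1,\dots,Y^s$ from $G$ to $H$ on a space $\mathcal{K}$, such that $X_x=\sum_cX^c_x$ and $Y_x=\sum_cY^c_x$ are projections with $X_x+Y_x=1$.

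On $\mathcal{B}\otimes\mathcal{K}$ consider the following $2m+s$ families, each indexed by $(x,y)$:
\begin{align}
&R^a_{x,y}\otimes X_x&&(a\in[m]),\label{eq:fam1}\\
&SR^a_{x,y}S^*\otimes Y_x&&(a\in[m]),\label{eq:fam2}\\
&N_x\otimes X^c_{x,y}+SN_xS^*\otimes Y^c_{x,y}&&(c\in[s]).\label{eq:fam3}
\end{align}
The families \eqref{eq:fam1} and \eqref{eq:fam2} are partial quantum homomorphisms from $G$ to $H$ because $R^a$ is. By \eqref{eq:disjointfailure}, the members of \eqref{eq:fam3} are projections, and the product of those at $(x,y)$ and $(x',y')$ is
\begin{equation}
N_xN_{x'}\otimes X^c_{x,y}X^c_{x',y'}+SN_xN_{x'}S^*\otimes Y^c_{x,y}Y^c_{x',y'}.
\end{equation}
So \eqref{eq:fam3} inherits (Q1) and (Q2) from $X^c$ and $Y^c$.

For fixed $x$, the sum of all the projections \eqref{eq:fam1}--\eqref{eq:fam3} is
\begin{equation}
(R_x+N_x)\otimes X_x+S(R_x+N_x)S^*\otimes Y_x=1.
\end{equation}
Projections that add up to the identity are pairwise orthogonal, so $G\qto K_{2m+s}*H$. Minimality gives $k\le2m+\lceil k/2\rceil$, that is, $k\le4m+1$.
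\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:covering}]
Apply Lemma~\ref{lem:repeat} with $m=\lceil p^{-1}\ln(2n)\rceil$. For each $x$,
\begin{equation}
\tau(1-R_x)\le(1-p)^m\le e^{-pm}\le\frac1{2n}.
\end{equation}
Therefore the intersection of the $n$ subspaces $\ran R_x$ has at least half the dimension of the space, and Lemma~\ref{lem:half} applies.
\end{proof}

Taking $H=K_1$ gives $\chi_q(G)\le4p^{-1}\ln(2n)+5$ for every $0<p<1/\xi_f(G)$. This proves \eqref{eq:log}.

\section{A bound independent of the number of vertices}\label{sec:square}

If the number of attempts in Lemma~\ref{lem:repeat} does not grow with $n$, the failure subspaces are small, but together they may span the whole space. To apply Lemma~\ref{lem:half} we will cover them using an auxiliary space of comparable dimension.

The construction uses two random matrix estimates, proved in Appendix~\ref{sec:proofs}. In both, $n$ affects only how large the dimension has to be. All spaces in this section are real, and we complexify at the end.

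\begin{lemma}\label{lem:subspace}
Fix integers $K,n\ge1$ and let $r$ be sufficiently large. For any $n$ projections $P_v$ of rank $16r$ on $\R^{16Kr}$ there is an isometry $T:\R^r\to\R^{16Kr}$ with $T^*P_vT\ge\frac1{3K}$ for all $v$.
\end{lemma}

\begin{lemma}\label{lem:rotations}
Fix integers $M\ge100$ and $n\ge1$ and let $D$ be sufficiently large. For any $n$ projections $Q_v$ on $\R^D$ of rank at most $D/(16M)$ there are orthogonal matrices $U_1,\dots,U_M$ with $\sum_jU_jQ_vU_j^*\le2$ for all $v$.
\end{lemma}

\begin{proposition}\label{prop:square}
Let $K\ge2$ be an integer. If a nonempty graph $G$ has a partial quantum homomorphism to $K_1$ of density at least $1/K$, then $\chi_q(G)\le1548K^2+1$.
\end{proposition}
\begin{proof}
We are given projections $P_v$ with $\tau(P_v)\ge1/K$ and $P_uP_v=0$ for adjacent $u,v$. Regard the underlying space as a real one, tensor with an identity, and pass to subprojections. In this way we may assume that the $P_v$ have rank $16r$ and act on $\R^d$, where $d=16Kr$ and $r$ is as large as we wish. Set
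\begin{equation}
m=3K^2,\qquad B=32K,\qquad L=6K,\qquad M=BL=192K^2.
\end{equation}
We construct a partial quantum homomorphism from $G$ to $K_{m+2M}$ that satisfies the hypothesis of Lemma~\ref{lem:half} with $H=K_1$. Since $m+2M=387K^2$, this proves the proposition.

\emph{Step 1: an operator-valued vector colouring.} With $T$ from Lemma~\ref{lem:subspace}, define
\begin{equation}
A_v=P_vT(T^*P_vT)^{-1}-T:\ \R^r\to\R^d.
\end{equation}
The map $C_v=P_vT(T^*P_vT)^{-1}$ satisfies $T^*C_v=1$ and $C_v^*C_v=(T^*P_vT)^{-1}$. For adjacent $u,v$ we also have $C_u^*C_v=0$. Therefore
\begin{equation}\label{eq:vectorcolouring}
A_u^*A_v=-1\quad\text{for adjacent }u,v,\qquad A_v^*A_v=(T^*P_vT)^{-1}-1\le3K.
\end{equation}
This is a matrix version of a vector colouring \cite{kms}. What matters is that the ratio $d/r$ depends only on $K$.

\emph{Step 2: colouring most of the space.} Lemma~\ref{lem:repeat} gives projections $R_v^1,\dots,R_v^m$ on $\mathcal{B}=(\R^d)^{\otimes m}$ that form a partial quantum homomorphism to $K_m$. Let $b=\dim\mathcal{B}$ and $N_v=1-\sum_aR_v^a=(1-P_v)^{\otimes m}$. Then
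\begin{equation}\label{eq:delta}
\delta:=\tau(N_v)=(1-1/K)^m\le e^{-3K}\le\frac1{100K^2}.
\end{equation}
Define
\begin{equation}
\mathcal{T}=(\R^r\otimes\mathcal{B})^{\oplus B},\qquad\mathcal{R}=\mathcal{R}'=\R^d\otimes\mathcal{B}.
\end{equation}
We work in the space $\mathcal{T}\oplus\mathcal{R}\oplus\mathcal{R}'$. Since $\dim\mathcal{T}=32Krb$ and $\dim\mathcal{R}=16Krb$, the subspace $\mathcal{T}$ has exactly half the dimension.

The first $m$ colours are the projections $(1\otimes R_v^a)^{\oplus B}$ on $\mathcal{T}$, extended by zero. At the vertex $v$ they cover all of $\mathcal{T}$ except the range of
\begin{equation}
\Pi_v=(1\otimes N_v)^{\oplus B}.
\end{equation}
It remains to cover $\ran\Pi_v$ with $2M$ further colours, whose ranges are orthogonal to $\mathcal{T}\ominus\ran\Pi_v$.

\emph{Step 3: cancelling the overlaps along edges.} Let $\mathcal{D}_v=\R^r\otimes\ran N_v$, which has dimension $\delta rb$. Let $\iota_v:\mathcal{D}_v\to\R^r\otimes\mathcal{B}$ be the inclusion, and let $\iota_v^i:\mathcal{D}_v\to\mathcal{T}$ be the inclusion into the $i$th summand. Put $t_v=(A_v\otimes1)\iota_v:\mathcal{D}_v\to\mathcal{R}$. By \eqref{eq:vectorcolouring},
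\begin{equation}\label{eq:tails}
t_u^*t_v=-\iota_u^*\iota_v\quad\text{for adjacent }u,v,\qquad t_vt_v^*\le3K\,Q_v,
\end{equation}
where $Q_v$ is the projection onto $\ran t_v$. By \eqref{eq:delta} and $K\ge2$,
\begin{equation}
\frac{M\rank Q_v}{\dim\mathcal{R}}\le\frac{192K^2\delta}{16K}=12K\delta\le\frac1{16}.
\end{equation}
For large $r$, Lemma~\ref{lem:rotations} thus gives orthogonal maps $U_{i\ell}$ on $\mathcal{R}$, indexed by $i\in[B]$ and $\ell\in[L]$, with
\begin{equation}\label{eq:spread}
\sum_{i,\ell}U_{i\ell}\,t_vt_v^*\,U_{i\ell}^*\le6K=L\qquad\text{for all }v.
\end{equation}

The new colours are indexed by $\Lambda=[B]\times[L]\times\{1,-1\}$. For $\lambda=(i,\ell,\sigma)$ define
\begin{equation}
w_v^\lambda:\mathcal{D}_v\to\mathcal{T}\oplus\mathcal{R},\qquad w_v^\lambda z=\frac1{\sqrt{2L}}\bigl(\iota_v^iz,\ \sigma U_{i\ell}t_vz\bigr).
\end{equation}
By \eqref{eq:tails},
\begin{equation}\label{eq:edgezero}
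(w_u^\lambda)^*w_v^\lambda=\frac1{2L}(\iota_u^*\iota_v+t_u^*t_v)=0\qquad\text{for adjacent }u,v.
\end{equation}
Let $W_v:\mathcal{D}_v^{\oplus\Lambda}\to\mathcal{T}\oplus\mathcal{R}$ be the map whose restriction to the summand $\lambda$ is $w_v^\lambda$. In $W_vW_v^*=\sum_\lambda w_v^\lambda(w_v^\lambda)^*$ the blocks between $\mathcal{T}$ and $\mathcal{R}$ cancel in the sum over $\sigma$. Hence
\begin{equation}\label{eq:WW}
W_vW_v^*=\Pi_v\oplus\frac1L\sum_{i,\ell}U_{i\ell}\,t_vt_v^*\,U_{i\ell}^*.
\end{equation}
By \eqref{eq:spread}, $W_v$ is a contraction.

\emph{Step 4: dilation to projections.} The domain of $W_v$ has dimension $2M\delta rb\le4rb$. The projection $P_v\otimes1$ on $\mathcal{R}'$ has rank $16rb$. So we can choose an isometry $Z_v:\mathcal{D}_v^{\oplus\Lambda}\to\mathcal{R}'$ with range inside $\ran(P_v\otimes1)$, and then $Z_u^*Z_v=0$ for adjacent $u,v$. The map
\begin{equation}
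V_v:\mathcal{D}_v^{\oplus\Lambda}\to\mathcal{T}\oplus\mathcal{R}\oplus\mathcal{R}',\qquad V_vz=\bigl(W_vz,\ Z_v(1-W_v^*W_v)^{1/2}z\bigr)
\end{equation}
is an isometry. Let $V_v^\lambda$ be its restriction to the summand $\lambda$. We assign to the colour $\lambda$ at $v$ the projection $V_v^\lambda(V_v^\lambda)^*$, and check the required properties.

For fixed $v$ these projections are pairwise orthogonal, because $V_v$ is an isometry. They are orthogonal to the first $m$ colours at $v$, because the $\mathcal{T}$-component of $V_vz$ always lies in $\ran\Pi_v$. For adjacent $u,v$ we have $(V_u^\lambda)^*V_v^\lambda=0$, by \eqref{eq:edgezero} and $Z_u^*Z_v=0$.

Finally, let $y\in\ran\Pi_v$ and $z=W_v^*y$. By \eqref{eq:WW} we have $W_vz=y$. Then $W_v^*W_vz=z$, so the $\mathcal{R}'$-component of $V_vz$ vanishes and $V_vz=y$. Thus the new colours cover $\ran\Pi_v$, and the $m+2M$ colours together cover $\mathcal{T}$ at every vertex. Lemma~\ref{lem:half} gives $\chi_q(G)\le4\cdot387K^2+1$.
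\end{proof}

\begin{proof}[Proof of \eqref{eq:square}]
If $G$ has no edges, then $\chi_q(G)=\xi_f(G)=1$. Otherwise $\xi_f(G)\ge2$, and $K=\lfloor\xi_f(G)\rfloor+1$ satisfies $\xi_f(G)<K\le\frac32\xi_f(G)$. Proposition~\ref{prop:square} gives $\chi_q(G)\le3483\,\xi_f(G)^2+1\le3500\,\xi_f(G)^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:kneser}]
Assign to each $r$-subset of $[3r]$ its coordinate projection on $\mathbb{C}^{3r}$. This has density $1/3$, so Proposition~\ref{prop:square} with $K=3$ gives $\chi_q\le13933$. The equality $\chi=r+2$ is a case of Lov\'asz's theorem $\chi(K(n,r))=n-2r+2$ for $n\ge2r$ \cite{lovasz78}.
\end{proof}

By \eqref{eq:sandwich} we also get $\chi_q\le3500\,\chi_*^2$. So restricting a colouring protocol to maximally entangled states and projective measurements increases the number of colours at most quadratically.

\section{Probabilistic refinement of quantum spectral points}\label{sec:refinement}

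In tensor powers the logarithmic factor in Theorem~\ref{thm:covering} disappears. The resulting inequality plays the role of \cite[Lemma 3.1]{vrana}.

\begin{proposition}\label{prop:partialmonotone}
Let $G,H$ be nonempty graphs and $f\in\Delta_q(\graphs)$. If there is a partial quantum homomorphism from $\ol H$ to $\ol G$ of density at least $p>0$, then $f(H)\le f(G)/p$.
\end{proposition}
\begin{proof}
Apply Theorem~\ref{thm:covering} to the $n$th tensor power. It gives $\ol H^{*n}\qto K_k*\ol G^{*n}$ for some $k\le4p^{-n}\ln(2|V(H)|^n)+5$. These two graphs are the complements of $H^{\boxtimes n}$ and $\ol{K_k}\boxtimes G^{\boxtimes n}$. Therefore $f(H)^n\le kf(G)^n$. Take $n$th roots and let $n\to\infty$.
\end{proof}

\subsection{Convexity}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
If \eqref{eq:refined} holds, then maximizing over $P$ and using Theorem~\ref{thm:vrana}(ii) gives $f(H)\le f(G)$ whenever $\ol H\qto\ol G$. So $f\in\Delta_q(\graphs)$.

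Conversely, let $f\in\Delta_q(\graphs)$. By continuity we may assume that $P$ is rational. Put $Q=E_*P$, fix $\epsilon>0$, and let $n$ be a multiple of a common denominator of $P$. For $x\in T^n_P$ the numbers
\begin{equation}
\tau\bigl((E^{\otimes n})_{x,v}\bigr)=\prod_{i=1}^n\tau(E_{x_i,v_i})\qquad(v\in V(G)^n)
\end{equation}
form a product distribution. Under it, the empirical distribution of $v$ has mean $Q$, and each of its entries has variance at most $1/n$. By Chebyshev's inequality, $T^n_{Q,\epsilon}$ has probability at least $1/2$ for all large $n$, uniformly in $x$.

The restriction of $E^{\otimes n}$ to inputs in $T^n_P$ and outputs in $T^n_{Q,\epsilon}$ therefore has density at least $1/2$. Proposition~\ref{prop:partialmonotone} gives
\begin{equation}
f(H^{\boxtimes n}[T^n_P])\le2f(G^{\boxtimes n}[T^n_{Q,\epsilon}]).
\end{equation}
Take logarithms and divide by $n$. Letting $n\to\infty$ and then $\epsilon\to0$ yields \eqref{eq:refined}, by Theorem~\ref{thm:vrana}(i).

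The distribution $E_*P$ does not depend on $f$, so the inequalities \eqref{eq:refined} are linear in $F$. Together with Theorem~\ref{thm:vrana}(iv), this proves convexity.
\end{proof}

For example, interpolating between the refinements of the Lov\'asz number and of the complex fractional Haemers bound, as in \cite[Section 4.5]{vrana}, gives upper bounds on $\Theta_q$ and not only on the Shannon capacity.

\subsection{Regularized chromatic numbers}

\begin{proof}[Proof of Theorem~\ref{thm:rates}(i) and (ii)]
Let $G_n$ be $G^{*n}$ or $G^{\boxtimes n}$. By \eqref{eq:sandwich} and \eqref{eq:log},
\begin{equation}
\xi_f(G_n)\le\chi_*(G_n)\le\chi_q(G_n)\le\xi_f(G_n)\bigl(4\ln(2|V(G)|^n)+5\bigr).
\end{equation}
Hence the three sequences have the same exponential growth rate. For costrong powers it is $\xi_f(G)$, by Theorem~\ref{thm:lz}. For strong powers the limit exists by Fekete's lemma, since tensoring representations shows that $\xi_f$ is submultiplicative under $\boxtimes$.

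Proposition~\ref{prop:partialmonotone}, applied to partial quantum homomorphisms from $\ol G$ to $K_1$, gives $f(G)\le\xi_f(\ol G)$ for every $f\in\Delta_q(\graphs)$. By Theorem~\ref{thm:lz}, the right hand side is itself a point of $\Delta_q(\graphs)$.
\end{proof}

\subsection{Quantum Shannon capacity}

\begin{proof}[Proof of Theorem~\ref{thm:rates}(iii)]
We first show that $\alpha_p(G)\le f(G)$ for every $f\in\Delta_q(\graphs)$. Let $(P_v)_v$ be projections, not all zero, that are orthogonal on the edges of $G$. Put $a=\sum_v\tau(P_v)$, and let $Q$ be the rational distribution $Q(v)=\tau(P_v)/a$.

Let $n$ be a multiple of a common denominator of $Q$. The projections $P_{x_1}\otimes\dots\otimes P_{x_n}$ with $x\in T^n_Q$ form a partial quantum homomorphism from $G^{*n}[T^n_Q]$ to $K_1$, of density
\begin{equation}
\prod_{v:\,Q(v)>0}\tau(P_v)^{nQ(v)}=a^n2^{-n\mathrm{H}(Q)}.
\end{equation}
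The complement of $G^{*n}[T^n_Q]$ is $\ol G^{\boxtimes n}[T^n_Q]$. So Proposition~\ref{prop:partialmonotone} and Theorem~\ref{thm:vrana}(i) give $F(\ol G,Q)\le\mathrm{H}(Q)-\log a$. By Theorem~\ref{thm:vrana}(iii) and (ii),
\begin{equation}
\log a\le\mathrm{H}(Q)-F(\ol G,Q)\le F(G,Q)\le\log f(G).
\end{equation}

Theorem~\ref{thm:lz} now gives $\alpha_p\le\Theta_q$ for all nonempty graphs. Therefore
\begin{equation}
\alpha_q(G^{\boxtimes n})\le\alpha_p(G^{\boxtimes n})\le\Theta_q(G^{\boxtimes n})=\Theta_q(G)^n,
\end{equation}
and the claim follows by taking $n$th roots.
\end{proof}

\appendix

\section{Proofs}\label{sec:proofs}

We use the following estimate \cite[Theorem II.13]{ds}. Let $\Gamma$ be an $a\times b$ matrix of independent standard real Gaussians with $a\ge b$, and let $s>0$. Then each of the inequalities
\begin{equation}\label{eq:gaussian}
\norm{\Gamma}\le\sqrt a+\sqrt b+s,\qquad\sigma_{\min}(\Gamma)\ge\sqrt a-\sqrt b-s
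\end{equation}
fails with probability at most $e^{-s^2/2}$, where $\sigma_{\min}$ is the smallest singular value.

\begin{proof}[Proof of Lemma~\ref{lem:subspace}]
Fix $s$ with $(n+1)e^{-s^2/2}<1$, and let $\Gamma$ be a Gaussian $16Kr\times r$ matrix. In an orthonormal basis of $\ran P_v$, the map $P_v\Gamma$ is a Gaussian $16r\times r$ matrix. By \eqref{eq:gaussian} and a union bound, some $\Gamma$ satisfies
\begin{equation}
\norm{\Gamma z}\le\bigl((4\sqrt K+1)\sqrt r+s\bigr)\norm z,\qquad\norm{P_v\Gamma z}\ge(3\sqrt r-s)\norm z
\end{equation}
for all $z$ and $v$. As $r\to\infty$, the squared ratio of the second constant to the first tends to $9/(4\sqrt K+1)^2$, which exceeds $1/(3K)$. So for large $r$ the map $\Gamma$ is injective, and $\norm{P_vx}^2\ge\norm x^2/(3K)$ on $\ran\Gamma$. Let $T$ be an isometry onto $\ran\Gamma$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rotations}]
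Enlarging the projections, we may assume that $Q_v=J_vJ_v^*$ for isometries $J_v:\R^q\to\R^D$, where $q=\lfloor D/(16M)\rfloor$. Fix $s$ with $n(M+1)e^{-s^2/2}<1$, and let $U_1,\dots,U_M$ be independent Haar distributed orthogonal matrices.

For fixed $v$, the isometries $U_jJ_v$ are independent and uniformly distributed. They have the same joint law as $\Gamma_j(\Gamma_j^*\Gamma_j)^{-1/2}$ for independent Gaussian $D\times q$ matrices $\Gamma_j$. The norm of the block row formed by the latter is at most $\norm{[\Gamma_1\ \cdots\ \Gamma_M]}/\min_j\sigma_{\min}(\Gamma_j)$. By \eqref{eq:gaussian}, with probability at least $1-(M+1)e^{-s^2/2}$,
\begin{equation}
\Bigl\|\sum_jU_jQ_vU_j^*\Bigr\|^{1/2}=\norm{[U_1J_v\ \cdots\ U_MJ_v]}\le\frac{\sqrt D+\sqrt{Mq}+s}{\sqrt D-\sqrt q-s}.
\end{equation}
We have $Mq\le D/16$ and $q\le D/1600$, and $(1+\frac14)/(1-\frac1{40})<\sqrt2$. So the right hand side is less than $\sqrt2$ for large $D$. A union bound over $v$ completes the proof.
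\end{proof}

\end{document}
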